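\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ol}{\overline}

\begin{document}
\title{\bf Sharp transition between blocking and propagation for fronts in planar random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study fronts driven by a constant force through a planar random medium which hinders their motion and may locally reverse it. For the forced motion by curvature, we prove that there is no intermediate regime between blocking and propagation with a positive speed. Below a deterministic critical force, every front, whatever its shape and direction, stops within a logarithmic distance of its initial position. Above it, fronts invade the plane at a positive speed. The medium is generated by bounded independent variables, and it need not be weak or dilute. For the bistable reaction-diffusion equation, the thresholds for blocking and for propagation with a positive speed both converge to this critical force as the width of the transition layer tends to zero.
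\end{abstract}

\tableofcontents

\section{Introduction and main results}

We begin with the equations and the random medium. We then discuss the problem of the intermediate regime and state the main results. The section ends with the geometric objects on which the proofs rest, and with the limits of the method.

\subsection{Bistable fronts in a random medium}

Consider the bistable equation
\begin{equation}\label{rd}
u_t=\Delta u+\frac1{\eps^2}f_\eps(x,u)\ \text{ in }\R^2,\qquad f_\eps(x,u)=u(1-u)\Big(u-\frac12+\frac{\eps\,a(x)}{\sqrt2}\Big),
\end{equation}
where $0\le u\le1$ and $\eps>0$ measures the width of the transition between the states $0$ and $1$. When $a$ is constant, this equation has the planar fronts $\phi((at-x\cdot e)/\eps)$, where $|e|=1$ and
$$\phi(s)=\big(1+e^{-s/\sqrt2}\big)^{-1}.$$
Their speed is $a$. When $a$ depends on $x$ and $\eps\to0$, the region occupied by the state $1$ moves with the outward normal velocity
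\begin{equation}\label{flow}
V=a(x)-\kappa,
\end{equation}
where $\kappa$ is the curvature of its boundary, see \cite{BSS}. We understand \eqref{flow} in the level set sense. Namely, an open set $\Omega_0$ evolves into $\Omega_t=\{v(t,\cdot)>0\}$, where $v$ is the viscosity solution of
\begin{equation}\label{ls}
v_t=|\nabla v|\Big(\operatorname{div}\frac{\nabla v}{|\nabla v|}+a(x)\Big),\qquad v(0,\cdot)=\min\big(\dist(\cdot,\R^2\setminus\Omega_0),1\big).
\end{equation}
For bounded Lipschitz $a$, this problem is well posed and satisfies the comparison principle \cite{BSS,G}.

In this paper, $a$ is the difference between a constant driving force $F$ and a random resistance:
\begin{equation}\label{medium}
a(x)=F-b(x),\qquad b(x)=\sum_{k\in\Z^2}q(\omega_k)\,\chi(x-k).
\end{equation}
We make the following assumptions throughout.
\begin{itemize}
\item The $\omega_k$ are independent standard Gaussian variables.
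\item The function $q$ is bounded, nondecreasing and Lipschitz continuous, with constant $\Lambda>0$. We set $m_-=\inf q$ and $m_+=\sup q$.
\item The function $\chi\ge0$ is Lipschitz continuous, is supported in $\{|x|<\ell\}$ for some $\ell\ge2$, is invariant under the symmetries of the square $Q=[-\frac12,\frac12]^2$, and satisfies $\sum_k\chi(\cdot-k)=1$.
\end{itemize}
The Gaussian variables only serve as a parametrization. The resistances $q(\omega_k)$ may for instance be uniform on an interval, or have any law on a compact interval with a density bounded from below. The function $b$ ranges in $[m_-,m_+]$ and is Lipschitz continuous, with a deterministic constant $K$. We write $B(x,r)$ for open discs, and $B_r=B(0,r)$.

\subsection{Blocking, propagation and the intermediate regime}

In their theory of generalized transition waves \cite{BH}, Berestycki and Hamel classify the fronts of heterogeneous media according to the motion of their interfaces. They distinguish in particular the quasi-stationary fronts, whose interfaces stay at a bounded distance from each other, the almost-stationary ones, whose mean speed is zero, and the invasions with a positive mean speed. In a homogeneous bistable medium, all transition fronts have the mean speed of the planar front \cite{H}. In a heterogeneous one, fronts can be blocked \cite{X}. It is then natural to ask whether a front which is not blocked must have a positive speed.

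For periodic models, Dirr and Yip \cite{DY} found a single critical force separating stationary from pulsating fronts. For random reaction-diffusion equations in several dimensions, the results of \cite{LZ,ZZ} on front speeds assume a positive lower bound on the speed, which rules out blocking. When the medium is able to stop the motion, there are a priori two critical forces. Fronts are blocked below the first one, and they have a positive speed above the second one. Between the two, a front would advance forever with zero mean speed. The problem of the sharpness of the depinning transition is to decide whether this intermediate regime exists.

Most of the known results concern small or large forces. Blocking by small forces was proved in \cite{DDS} for interfaces which are graphs. For curvature-driven motion through random obstacles, the scaling of the blocking force was obtained in \cite{CDO}, and homogenization is studied in \cite{FI}. The absence of blocking, and the positivity of the speed, were proved for large forces in \cite{CDL,DS}, for semilinear models of graphs. An example in \cite{DS} shows that motion with zero speed does occur for dependent obstacles. The closest work to ours is that of Bodineau and Teixeira \cite{BT}. They give a finite-size criterion for the positivity of the speed of lattice interfaces, and they show that it holds up to the threshold for a particular model of Lipschitz graphs. To our knowledge, the problem was open for \eqref{flow}, whose interfaces form overhangs and change their topology.

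\subsection{The critical force}

Our first result shows that the two critical forces coincide for \eqref{flow}, and that they do not depend on the direction or on the shape of the front.

\begin{theo}\label{th1}
There is a deterministic number $F_c\in[m_-,m_+]$ with the following properties. For every $F\ne F_c$, there are constants $c,C>0$ and a random number $R$ such that, almost surely, the solutions of \eqref{flow} behave as follows.
\begin{itemize}
\item[\rm(i)] If $F<F_c$, then, for every nonempty open set $\Omega_0$ and every $t\ge0$,
$$\Omega_t\subset\big\{x\in\R^2;\ \dist(x,\Omega_0)\le C\log(2+|x|)+R\big\}.$$
\item[\rm(ii)] If $F>F_c$ and if $\Omega_0$ contains a half-plane or the disc $B_R$, then, for all $t$ large enough, every point of $B_{ct}$ is within distance $C\log t$ of a unit disc contained in $\Omega_t$.
\end{itemize}
\end{theo}

In case (i), bounded sets stay bounded, and a flat front of any direction remains forever in a logarithmic neighborhood of its initial line. Some unbounded corrections are unavoidable. Indeed, $B_n$ contains discs with radius of order $\sqrt{\log n}$ on which $b$ is close to $m_-$, and others on which $b$ is close to $m_+$. When $m_-<F<m_+$, the former let the front advance, while the latter are left behind as permanent holes. For this reason, the uniform bounds of \cite{BH} have to be relaxed in a random medium.

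The same number $F_c$ governs the reaction-diffusion equation.

\begin{theo}\label{th2}
For every $\delta>0$, there are constants $\eps_0,c,C>0$ and a random number $R$ such that, almost surely, the following holds for all $\eps\in(0,\eps_0]$ and all solutions $0\le u\le1$ of \eqref{rd}.
\begin{itemize}
\item[\rm(i)] If $F\le F_c-\delta$ and $u(0,\cdot)\le\eps^2$ outside a nonempty set $\Omega_0$, then $u(t,x)\le2\eps^2$ whenever $t\ge0$ and $\dist(x,\Omega_0)>C\log(2+|x|)+R$.
\item[\rm(ii)] If $F\ge F_c+\delta$ and $u(0,\cdot)\ge1-\eps^2$ in a half-plane or in $B_R$, then, for all $t$ large enough, every point of $B_{ct}$ is within distance $C\log t$ of a unit disc on which $u(t,\cdot)\ge1-2\eps^2$.
\end{itemize}
\end{theo}

Here $\eps$ is fixed and the time is unbounded. Hence this statement is not a consequence of the convergence of \eqref{rd} to \eqref{flow} on bounded time intervals.

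\subsection{Barriers and pinned sets}

The critical force is the threshold of a percolation problem for curves. A \emph{test function at $z$} is a $C^2$ function $\psi$, defined near $z$, such that $\psi(z)=0$ and $\nabla\psi(z)\neq0$. Its \emph{region} is the set $\{\psi>0\}$, and its curvature is
$$\kappa(\psi)=-\operatorname{div}\Big(\frac{\nabla\psi}{|\nabla\psi|}\Big)(z).$$
Thus a disc of radius $r$ has curvature $1/r$, and its exterior has curvature $-1/r$. An \emph{arc} is an oriented simple curve with two endpoints which, near each of its interior points, is a Lipschitz graph in some orthonormal frame.

\begin{defi}[Pinned sets and barriers]
A closed set $Z$ is \emph{pinned} for the function $a$ if $\kappa(\psi)\ge a(z)$ for every $z\in Z$ and every test function $\psi$ at $z$ whose region does not meet $Z$ near $z$.

An arc is a \emph{barrier} for $a$ if $\kappa(\psi)\ge a(z)$ for every interior point $z$ and every test function $\psi$ at $z$ whose region lies strictly on the left of the arc near $z$. Single points are barriers by convention.

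When $a=F-b$, we speak of \emph{$F$-pinned sets} and \emph{$F$-barriers}.
\end{defi}

A pinned set resists invasion from outside, and a barrier resists invasion from its left. Locally finite unions of pinned sets are pinned, and subarcs of barriers are barriers.

For $n\ge1$, let $A_n(F)$ be the event that some $F$-barrier contained in $\ol B_n$ starts in $Q$ and ends on $\partial B_n$. We set
$$\theta_n(F)=\PP(A_n(F)),\qquad\theta(F)=\lim_{n\to\infty}\theta_n(F),\qquad F_c=\sup\big\{F<m_+;\ \theta(F)>0\big\}.$$
The function $\theta$ is nonincreasing. Segments are $F$-barriers when $F\le m_-$, whence $m_-\le F_c\le m_+$.

\begin{theo}\label{th3}
{\rm(i)} If $F_c<F<m_+$, then $\theta_n(F)\le Ce^{-cn}$ for some constants $c,C>0$.

{\rm(ii)} If $F<F_c$, there is $C_0>1$ such that the probability that there is a compact $F$-pinned set $Z$ with $\ol B_L\subset Z\subset B_{C_0L}$ tends to $1$ as the integer $L$ tends to $+\infty$.
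\end{theo}

The idea of relating pinning to percolation is classical \cite{TL,DDS}. Part (i) uses the decision tree method of Duminil-Copin, Raoufi and Tassion \cite{DRT}. The main new step is part (ii), in which long barriers with no prescribed geometry are turned into closed ones. Barriers are one-sided, and two of them which cross cannot in general be concatenated. The usual crossing arguments of planar percolation are therefore not available. Instead, we show by averaging over translations that two distant points are joined, with probability bounded from below, by a barrier with a single defect. A bounded number of defects can then be repaired at a bounded cost.

\subsection{Further comments}

Exchanging the roles of the states $0$ and $1$ gives a second critical force $F_c^-$, for retreating fronts. If $F_c^-<F<F_c$ and $\eps$ is small, the supersolution of Section~\ref{sec43} and the corresponding subsolution are ordered. They yield, for every straight line, a stationary front of \eqref{rd} which connects $0$ and $1$ across a logarithmic neighborhood of this line.

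We do not treat the value $F=F_c$. Nor do we prove that the two thresholds of \eqref{rd} are exactly equal for a fixed $\eps>0$, the difficulty being that nearby interfaces then interact. Lastly, the proofs use the topology of the plane in an essential way.

\medskip\noindent{\bf Outline of the paper.} In Section~\ref{sec2}, pinned sets are converted into stationary supersolutions. Section~\ref{sec3} contains the proof of part (i) of Theorem~\ref{th3}. In Section~\ref{sec4}, we prove part (ii) of Theorem~\ref{th3} and deduce the blocking statements of Theorems~\ref{th1} and~\ref{th2}. The propagation statements are proved in Section~\ref{sec5}.

\section{Pinned sets and stationary supersolutions}\label{sec2}

This section is deterministic. The function $a$ is bounded and $K$-Lipschitz, $Z$ is a nonempty closed set, and $d=\dist(\cdot,Z)$. The use of the distance function follows \cite{ESS,BSS}.

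Since $f_\eps(x,\phi)=-\phi''+\eps a\phi'$, any function $U=\phi(\xi/\eps)$ satisfies
\begin{equation}\label{id}
\Delta U+\eps^{-2}f_\eps(x,U)-U_t=\eps^{-1}\phi'(\xi/\eps)\,(\Delta\xi+a-\xi_t)\quad\text{where }|\nabla\xi|=1.
\end{equation}
For small $\eps$, the function $f_\eps(x,\cdot)$ is decreasing on $(-\infty,\frac15]$ and on $[\frac45,+\infty)$. Moreover, $\phi'$ is bounded from below where $\frac1{10}\le\phi\le\frac9{10}$. Hence, for every $\mu>0$ and all $\eps$ small enough,
\begin{equation}\label{lift}
\pm\,\eps^{-2}\big(f_\eps(x,\phi\pm\eps^2)-f_\eps(x,\phi)\big)\le\mu\,\eps^{-1}\phi'.
\end{equation}

\begin{lem}\label{parallel}
If $Z$ is pinned for $a$ and $r\ge0$, then $\{d\le r\}$ is pinned for $a-Kr$.
\end{lem}

\begin{proof}
Let $\psi$ be a test function at a point $z$ of $\{d\le r\}$, whose region lies in $\{d>r\}$ near $z$. Then $d(z)=r$. Let $z'\in Z$ satisfy $|z-z'|=r$. The translate of $\psi$ by $z'-z$ is a test function at $z'$, and its region does not meet $Z$ near $z'$. Thus $\kappa(\psi)\ge a(z')\ge a(z)-Kr$.
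\end{proof}

\begin{lem}\label{super}
Let $\delta>0$ and $r\in(0,1]$ satisfy $Kr\le\delta/2$, and let $Z$ be pinned for $a+\delta$. Then $\min(d,r)$ is a stationary viscosity supersolution of the equation in \eqref{ls}. Furthermore, if $\eps$ is smaller than a constant depending only on $\delta$, $r$ and $\|a\|_\infty$, then \eqref{rd} has a continuous stationary viscosity supersolution $w$ such that
$$\eps^2\le w\le1\ \text{ in }\R^2,\qquad w\le2\eps^2\ \text{ in }Z,\qquad w=1\ \text{ in }\{d\ge r\}.$$
\end{lem}

\begin{proof}
Let $\zeta\in C^2$ touch $\min(d,r)$ from below at $x$. If $\nabla\zeta(x)\ne0$, then $d(x)\le r$ and $\{\zeta>\zeta(x)\}\subset\{d>d(x)\}$ near $x$. Lemma~\ref{parallel} gives $\kappa(\zeta-\zeta(x))\ge a(x)$, which is the required inequality. If $\nabla\zeta(x)=0$, we only have to check that $D^2\zeta(x)$ is not positive definite. This holds because a pinned set has no isolated point, so that $\min(d,r)$ has no strict local minimum.

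We turn to \eqref{rd}. Let $\xi\in C^2$ touch $d$ from below at a point $x$ with $0<d(x)\le r$, and let $z'\in Z$ be a nearest point to $x$. Then $\xi$ also touches $|\cdot-z'|$ from below. Hence $\nu=\nabla\xi(x)$ is a unit vector and $\xi_{\nu\nu}(x)\le0$. Together with Lemma~\ref{parallel}, which bounds the tangential second derivative, this gives
\begin{equation}\label{dist}
|\nabla\xi(x)|=1,\qquad\Delta\xi(x)+a(x)\le-\delta/2.
\end{equation}
Choose a smooth function $\Theta$ on $[0,+\infty)$ such that $\Theta'(0)=0$, $\Theta'>0$ in $(0,+\infty)$, and $\Theta(s)=s-r/2$ for $s\ge r/4$. Set
$$G=\phi(\Theta/\eps)+\eps^2,\qquad w=\min\big(G(d),1\big).$$
The stated bounds on $w$ hold for small $\eps$. On $[0,r/4]$, the derivatives $G'$ and $G''$ are exponentially small as $\eps\to0$, while $\eps^{-2}f_\eps(x,G)\le-1/4$.

Let $\zeta$ touch $w$ from below at $x$. We must show that $\Delta\zeta(x)+\eps^{-2}f_\eps(x,w(x))\le0$. This is clear if $w(x)=1$. If $d(x)=0$, then $\zeta\le G(|\cdot-x|)$, whence $\Delta\zeta(x)\le2G''(0)$, and the inequality follows. Otherwise $0<d(x)<r$, and $\zeta=G(\xi)$ near $x$ for a function $\xi$ which touches $d$ from below. By \eqref{dist},
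$$\Delta\zeta(x)\le G''(d(x))-G'(d(x))\,\big(a(x)+\delta/2\big).$$
This is enough when $d(x)\le r/4$. When $d(x)>r/4$, we conclude from \eqref{id}, \eqref{dist} and \eqref{lift} with $\mu=\delta/2$.
\end{proof}

\section{Exponential decay of the barriers above the critical force}\label{sec3}

We first collect some facts about barriers which are used in all the remaining sections. We then prove part (i) of Theorem~\ref{th3}.

\subsection{Monotonicity, symmetries and exploration}

Whether an arc is an $F$-barrier depends only on the $\omega_k$ such that $k$ is at distance less than $\ell$ from one of its interior points. This property is preserved when $\omega$ increases or when $F$ decreases. The events considered below are monotone, so that the Harris inequality applies to them. Recall that monotone subsets of $\R^n$ are Lebesgue measurable.

The law of the family of barriers is invariant under lattice translations and under the rotation by $\pi/2$. It is also invariant under a reflection of the lattice combined with the reversal of the orientation. In particular, the probability $\theta_n(F)$ does not change if the barriers are required to go from $\partial B_n$ to $Q$.

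For $\tau\in\R$, let $\omega+\tau=(\omega_k+\tau)_k$. Since $q$ is $\Lambda$-Lipschitz, for $\tau\ge0$,
\begin{equation}\label{shift}
\text{an $F$-barrier for $\omega+\tau$ is an $(F-\Lambda\tau)$-barrier for $\omega$,}
\end{equation}
and the same holds for pinned sets.

Let $D$ be a closed disc and let $S\subset D$ be compact. We \emph{explore the barriers in $D$ starting in $S$} by revealing the variables $\omega_k$ one at a time, as follows. A barrier is called \emph{known} if all the variables on which it depends have been revealed. In particular, single points are always known. As long as some unrevealed site lies within distance $2\ell$ of the end of a known barrier in $D$ starting in $S$, we reveal the first such site in lexicographic order. The procedure stops after finitely many steps, with a set $\mathcal R$ of revealed sites.

At that stage, every barrier $\gamma:[0,1]\to D$ starting in $S$ is known. Indeed, there is a largest $s$ such that $\gamma|_{[0,s]}$ is known. All sites within distance $2\ell$ of $\gamma(s)$ belong to $\mathcal R$, which forces $s=1$. Consequently,
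\begin{equation}\label{explo}
\mathcal R=\big\{k\in\Z^2;\ \dist(k,\gamma)\le2\ell\ \text{ for some barrier $\gamma\subset D$ starting in $S$}\big\}.
\end{equation}
The barriers ending in $S$ are explored in the same way.

\subsection{Proof of part (i) of Theorem~\ref{th3}}

We use two known results. The first one is the OSSS inequality \cite{OSSS}; see \cite{DRT2} for general product spaces. Let $A$ be an event depending on finitely many independent variables, and let an algorithm determine $A$ by revealing them one at a time. Then
$$\PP(A)\big(1-\PP(A)\big)\le\sum_k\mathrm{rev}_k\,I_k.$$
Here $\mathrm{rev}_k$ is the probability that the $k$-th variable is revealed, and $I_k$ is the probability that the indicator of $A$ changes when this variable is resampled.

The second one is \cite[Lemma 3.1]{DRT}. Let $(h_n)_{n\ge0}$ be a convergent sequence of uniformly bounded, nonnegative, increasing, differentiable functions on a compact interval, such that $h_n'\ge nh_n/\sum_{i<n}h_i$ for $n\ge1$. Then there is $\tau_1$ in this interval such that $h_n(\tau)$ decays exponentially in $n$ for $\tau<\tau_1$, while $\lim_nh_n(\tau)\ge\tau-\tau_1$ for $\tau>\tau_1$.

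Fix $F'\in(F_c,F)$ with $F-F'\le\Lambda$. For $\tau\in[-1,0]$, set
$$g_0=1,\qquad g_n(\tau)=\PP\big(\omega+\tau\in A_n(F')\big)\ \text{ for }n\ge1.$$
These functions are smooth and nondecreasing in $\tau$. They are positive because $F'<m_+$. Given the other variables, the event $\{\omega+\tau\in A_n(F')\}$ occurs when $\omega_k$ exceeds some threshold $\zeta_k\in[-\infty,+\infty]$. The Gaussian distribution function $\Phi$ satisfies $\Phi(1-\Phi)\le C\Phi'$. Therefore
\begin{equation}\label{russo}
\sum_kI_k=2\sum_k\mathbb E\big[\Phi(\zeta_k)(1-\Phi(\zeta_k))\big]\le C\sum_k\mathbb E\big[\Phi'(\zeta_k)\big]=C\,g_n'(\tau).
\end{equation}

Let $j\in\{1,\dots,n\}$. A barrier realizing $A_n(F')$ splits into a barrier ending on $\partial B_j$ and a barrier starting on $\partial B_j$. Hence the exploration of these two families in $\ol B_n$ determines the event. By \eqref{explo}, the site $k$ is revealed only if some barrier joins the circle $\partial B_j$, in one direction or the other, to a point within distance $2\ell$ of $k$. Thus
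$$\mathrm{rev}_k\le C\,g_{\max(i-C,0)},\qquad\text{where }i=\big\lfloor\,\big||k|-j\big|\,\big\rfloor$$
and $C$ is an integer depending only on $\ell$. The average of this bound over $j$ is at most $Cn^{-1}\sum_{i<n}g_i$. The OSSS inequality and \eqref{russo} then give
$$g_n(1-g_n)\le\frac Cn\Big(\sum_{i<n}g_i\Big)g_n'.$$

Since $g_n(0)\to\theta(F')=0$, there is $n_0$ such that $g_n\le1/2$ on $[-1,0]$ for all $n\ge n_0$. Since $g_{n_0}(-1)>0$, we also have $\sum_{i<n+n_0}g_i\le C\sum_{i<n}g_{i+n_0}$ for $n\ge1$. The second result quoted above thus applies to $h_n=C'g_{n+n_0}$, for a large constant $C'$. As $h_n(0)\to0$, we get $\tau_1=0$. Hence $g_n(\tau)$ decays exponentially for every $\tau\in[-1,0)$. Finally, \eqref{shift} yields $\theta_n(F)\le g_n\big(-(F-F')/\Lambda\big)$, and the proof is complete.\hfill$\Box$

\section{Closed barriers and blocking below the critical force}\label{sec4}

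In this section, we assemble long barriers into closed curves, and closed curves into pinned sets. These sets then form walls which no front can cross.

\subsection{Joining two points with a single defect}

Fix $F_1<m_+$ such that $\theta(F_1)>0$. In this subsection, all barriers are $F_1$-barriers. Given an integer $L$ and $y\in\Z^2$, let $T_y$ be the increasing event that there are
\begin{itemize}
\item a barrier in $\ol B_L$ starting in $Q$, and
\item a barrier in $\ol B(y,L)$ ending in $y+Q$,
\end{itemize}
such that the end of the first one is within distance $3\ell$ of the start of the second one.

\begin{lem}\label{twopoint}
There is $c_1>0$ such that, for all large $L$, some $y\in\Z^2$ satisfies
$$c_1L\le|y|\le3L\qquad\text{and}\qquad\PP(T_y)\ge c_1.$$
\end{lem}

\begin{proof}
Let $\omega$ and $\omega'$ be two independent copies of the medium. Let $E_y$ be the event that $\omega$ has a barrier $\gamma\subset\ol B_L$ starting in $Q$, that $\omega'$ has a barrier $\gamma'\subset\ol B_L$ ending in $Q$, and that they can be chosen so that $\dist(\gamma,\gamma'+y)\le1$.

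\emph{Step 1: $\sum_y\PP(E_y)\ge cL^2$.} Divide $\partial B_L$ into twelve equal arcs. One of them, say $J$, is the end of a barrier in $\ol B_L$ starting in $Q$ with probability at least $\theta(F_1)/12$. Another one, say $J'$, is the start of a barrier in $\ol B_L$ ending in $Q$ with probability at least $\theta(F_1)/12$. After rotating $J$ by a multiple of $\pi/2$, we may assume that the angle between the midpoints of $J$ and $J'$ lies in $[\pi/4,3\pi/4]$. Hence, with probability at least $(\theta(F_1)/12)^2$, the media $\omega$ and $\omega'$ have barriers $\gamma$ and $\gamma'$ as above whose end-to-end displacements $v$ and $v'$ satisfy $|\det(v,v')|\ge L^2/10$.

For such barriers, the compact set $\gamma-\gamma'=\{x-x';\ x\in\gamma,\ x'\in\gamma'\}$ has area at least $|\det(v,v')|$. Indeed, $\gamma+\Z v$ and $\gamma'+\Z v'$ are two unbounded curves which follow two transversal lines at a bounded distance. The first one therefore meets every translate of the second one. This means that the translates of $\gamma-\gamma'$ by the lattice $\Z v+\Z v'$ cover the plane, which gives the bound on the area. As a consequence, at least $L^2/10$ squares $y+Q$ meet $\gamma-\gamma'$, and $E_y$ occurs for each of these $y$.

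\emph{Step 2: $\PP(T_y)\ge\PP(E_y)$.} Let $\omega''$ be the translate of $\omega'$ by $y$. Explore the barriers of $\omega$ in $\ol B_L$ starting in $Q$, and call $\mathcal R$ the revealed set. Let $\tilde\omega$ be equal to $\omega$ on $\mathcal R$ and to $\omega''$ outside $\mathcal R$. Since $\mathcal R$ is determined by the variables it contains, $\tilde\omega$ has the same law as $\omega$. All the explored barriers are barriers for $\tilde\omega$.

Assume that $E_y$ occurs. By \eqref{explo}, the curve $\gamma'+y$ comes within distance $2\le\ell$ of $\mathcal R$. Consider its final portion, after its last visit to the closed $\ell$-neighborhood of $\mathcal R$. This portion depends on no variable of $\mathcal R$, so it is a barrier for $\tilde\omega$. Its starting point is within distance $\ell$ of $\mathcal R$, hence within distance $3\ell$ of the end of an explored barrier. Thus $\tilde\omega\in T_y$.

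To conclude, observe that $E_y$ is empty when $|y|>3L$. If $c_1$ is small, the points with $|y|<c_1L$, and those with $\PP(E_y)<c_1$, together contribute less than $cL^2$ to the sum in Step~1. Some other point must therefore contribute.
\end{proof}

The next lemma extracts a simple curve from a closed one without increasing the number of pieces.

\begin{lem}\label{jordan}
Let a closed curve in $\R^2\setminus\{0\}$ be the concatenation of $k$ simple arcs, and assume that its winding number about $0$ is negative. Then there is a clockwise Jordan curve surrounding $0$ which is the concatenation of at most $k$ subarcs of these arcs, each run in its original direction.
\end{lem}

\begin{proof}
Consider all closed concatenations of at most $k$ such subarcs which have a negative winding number about $0$. By compactness, one of them minimizes the total length of the parameter intervals. If it had a double point, the two visits would belong to different pieces, since each piece is simple. Cutting at this point would produce two closed concatenations, each of them strictly shorter and made of at most $k$ pieces. One of them would have a negative winding number, which contradicts the minimality.
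\end{proof}

\subsection{Proof of part (ii) of Theorem~\ref{th3}}

Let $F<F_1<F_c$ and $\tau=(F_1-F)/(2\Lambda)$. We have $\theta(F_1)>0$ and $F_1<m_+$. Let $c_1$ and $y$ be given by Lemma~\ref{twopoint}, let $y^\perp$ be the image of $y$ by the rotation by $\pi/2$, and set $n_1=\lceil3/c_1\rceil$. All the constants below are independent of $L$.

\medskip\emph{Step 1: a closed curve with a bounded number of defects.} Run clockwise along the square with vertices $n_1(\pm y\pm y^\perp)$. This takes $8n_1$ steps, each equal to $\pm y$ or $\pm y^\perp$. To each step corresponds a translated and rotated copy of the event $T_y$. By the Harris inequality, all these events occur together with probability at least $c_1^{8n_1}$.

When they do, we join the consecutive barriers by segments of length at most $3\ell$. This gives a closed curve made of at most $k=32n_1$ simple arcs. The part attached to each step lies in the closed $L$-neighborhood of this step, which is convex. The curve is thus homotopic to the square within the $L$-neighborhood of the square. It lies in $B_{6n_1L}\setminus B_{2L}$ and its winding number about $0$ is $-1$. Lemma~\ref{jordan} provides a clockwise Jordan curve $\Gamma$ in this annulus, which surrounds $B_{2L}$ and is made of at most $k$ barriers and short segments.

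\medskip\emph{Step 2: repairing the defects.} Set $\eta=(m_+-F_1)/2$ and $\rho_1=\max(4\ell,1/\eta)$. Let $Z$ be the union of the closed domain bounded by $\Gamma$ and of the closed discs of radius $\rho_1$ centered at the junctions of $\Gamma$. For large $L$, we have $\ol B_{2L}\subset Z\subset B_{7n_1L}$.

We claim that $Z$ is $F_1$-pinned if $b\ge F_1+\eta$ on these discs. Let $\psi$ be a test function at $z\in Z$ whose region avoids $Z$ near $z$. If $z$ belongs to one of the discs, then $\kappa(\psi)\ge-1/\rho_1\ge F_1-b(z)$. Otherwise, $z$ is an interior point of one of the barriers forming $\Gamma$. The region of $\psi$ lies outside $\Gamma$, that is, on the left of this barrier. Hence again $\kappa(\psi)\ge F_1-b(z)$, and the claim is proved.

Choose $M$ such that $q(M)\ge F_1+\eta$. Define $\omega^*$ by replacing each $\omega_j$ by $\max(\omega_j,M)$, independently of everything else, with probability
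$$\beta=1-\sup_{s\le M}\frac{\Phi(s-\tau)}{\Phi(s)}>0.$$
Comparing the distribution functions shows that $\omega+\tau$ stochastically dominates $\omega^*$. The barriers of $\omega$ are barriers of $\omega^*$. The condition $b\ge F_1+\eta$ on the discs is achieved by making the replacement at a bounded number of sites. Therefore, with probability at least some $c_2>0$, the medium $\omega+\tau$ has an $F_1$-pinned set between $\ol B_{2L}$ and $B_{7n_1L}$.

\medskip\emph{Step 3: from a positive probability to a probability close to $1$.} We symmetrize on a torus, as in \cite{BR}, and we apply the sharp threshold theorem of Keller, Mossel and Sen \cite{KMS}. It states the following. Let $E\subset\R^n$ be increasing and invariant under a transitive group of permutations of the coordinates, and let $0<\alpha<1/2$. If a standard Gaussian vector $\omega$ satisfies $\PP(\omega\in E)\ge\alpha$, then
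$$\PP(\omega+\tau\in E)\ge1-\alpha\qquad\text{as soon as}\qquad\tau\ge\frac{C\log(1/(2\alpha))}{\sqrt{\log n}},$$
where $C$ is a universal constant.

Set $C_0=7n_1+1$, and consider the periodic medium generated by independent Gaussian variables indexed by the torus $(\Z/20n_1L\Z)^2$. In any disc of radius $C_0L$ centered at a site, it has the same law as the original medium. Let $E$ be the event that, for some site $x$, there is an $F_1$-pinned set between $\ol B(x,2L)$ and $B(x,7n_1L)$. This event is increasing and invariant under the translations of the torus, and $\PP(\omega+\tau\in E)\ge c_2$ by Step~2. Hence $\PP(\omega+2\tau\in E)\to1$ as $L\to+\infty$.

Choose sites $x_1,\dots,x_J$, with $J$ independent of $L$, such that every site of the torus is within distance $L$ of one of them. Let $E_i$ be the event that there is an $F_1$-pinned set between $\ol B(x_i,L)$ and $B(x_i,C_0L)$. These events are increasing, they have the same probability, and their union contains $E$. By the Harris inequality,
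$$\big(1-\PP(\omega+2\tau\in E_1)\big)^J\le1-\PP(\omega+2\tau\in E)\to0.$$
Since $F_1-2\Lambda\tau=F$, the conclusion follows from \eqref{shift}.\hfill$\Box$

\subsection{Proof of part (i) of Theorems~\ref{th1} and~\ref{th2}}\label{sec43}

Since $f_\eps$ is nondecreasing in $F$, it is enough to consider one value $F<F_c$. Fix $F'\in(F,F_c)$, and let $C_0$ be given by Theorem~\ref{th3} for $F'$. Call $j\in\Z^2$ \emph{good} if there is an $F'$-pinned set $Z_j$ with
$$\ol B(Lj,L)\subset Z_j\subset B(Lj,C_0L),$$
and \emph{bad} otherwise. These events have a finite range of dependence, which is bounded independently of $L$. The probability of being good tends to $1$ as $L\to+\infty$. We fix $L$ so large that, by \cite{LSS} and a Peierls argument, the diameter of the cluster of bad sites containing a given site has an exponential tail. Here diagonal neighbors are considered adjacent. By the Borel--Cantelli lemma, almost surely, the bad cluster of every $j$ has diameter at most $C\log(2+|j|)+R_0$, for some random $R_0$.

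Let $\Omega_0$ be given. Let $Z_0$ be the union of the sets $Z_j$ over the good sites $j$ such that $\dist(Lj,\Omega_0)>C_0L+1$. Let $U$ be the union of the components of $\R^2\setminus Z_0$ which meet the $1$-neighborhood of $\Omega_0$. Then $Z=\R^2\setminus U$ is $F'$-pinned, because $\partial U\subset Z_0\subset Z$. Moreover, $\dist(\cdot,Z)\ge1$ in $\Omega_0$.

Every $x\in U$ is joined to the $1$-neighborhood of $\Omega_0$ by a path avoiding $Z_0$. As long as this path is at distance larger than $(C_0+2)L$ from $\Omega_0$, it only meets squares $L(j+Q)$ with $j$ bad. It follows that
$$U\subset\big\{x;\ \dist(x,\Omega_0)\le C\log(2+|x|)+R\big\},$$
with $C$ and $R$ independent of $\Omega_0$.

There is nothing more to prove if $Z$ is empty. Otherwise, we apply Lemma~\ref{super} with $\delta=F'-F$. The solution of \eqref{ls} is initially below the supersolution $r^{-1}\min(d,r)$, whence $\Omega_t\subset U$ for all $t\ge0$. Likewise, the solution of \eqref{rd} is initially below $w$, whence $u(t,\cdot)\le2\eps^2$ outside $U$ for all $t\ge0$.\hfill$\Box$

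\section{Propagation above the critical force}\label{sec5}

This section is devoted to part (ii) of Theorems~\ref{th1} and~\ref{th2}. We single out favorable discs which are not surrounded by barriers, and we show that the invasion goes from one of them to the next in a bounded time.

\subsection{Seeds}

It is again enough to consider one value $F>F_c$. We assume that $F_c<m_+$. The simpler case $F_c=m_+$ is treated at the end. Fix $F'$ with $F_c<F'<\min(F,m_+)$, and set
$$\delta=F-F',\qquad\eta=(F'-m_-)/2>0.$$
Given $\rho\ge\max(8,2/\eta)$ and $L\in[\rho,+\infty]$, we call $y\in\Z^2$ an \emph{$L$-seed} if it satisfies the following two conditions.
\begin{itemize}
\item[(S1)] $b<F'-\eta$ in $\ol B(y,2\rho)$.
\item[(S2)] For every $s\ge\rho$, no $F'$-barrier contained in $B(y,10L)$ and meeting $\ol B(y,s)$ has diameter at least $s/4$.
\end{itemize}
Both events are decreasing, and (S1) has a positive probability. By part (i) of Theorem~\ref{th3} and a union bound, (S2) with $L=+\infty$ fails with probability at most $\sum_{s\ge\rho-1}Cs^2e^{-cs}$, the sum being over integers. We fix $\rho$ so that this sum is less than $1$. By the Harris inequality, $0$ is an $\infty$-seed with positive probability. Since $\infty$-seeds are $L$-seeds, the ergodic theorem gives
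\begin{equation}\label{seeds}
\PP\big(B_L\text{ contains an $L$-seed}\big)\to1\quad\text{as }L\to+\infty.
\end{equation}

Let $y$ satisfy (S1). Then $a\ge\delta+2/\rho$ in $\ol B(y,2\rho)$, so that $\ol B(y,\rho/2)$ is pinned for $-a+\delta$. The changes of unknown $u\mapsto1-u$ and $v\mapsto-v$ turn $a$ into $-a$. Lemma~\ref{super} thus provides, for both equations and for small $\eps$, a nonnegative stationary subsolution $w_y$ supported in $\ol B(y,\rho/2+1)\subset B(y,3\rho/4)$. For \eqref{ls}, it is positive in $\ol B(y,\rho/2)$. For \eqref{rd}, it satisfies
$$w_y\le1-\eps^2\ \text{ in }\R^2,\qquad w_y\ge1-2\eps^2\ \text{ in }\ol B(y,\rho/2).$$
We say that $y$ is \emph{invaded} at time $t$ if $u(t,\cdot)\ge w_y$ in the case of \eqref{rd}, and if $v(t,\cdot)\ge\lambda w_y$ for some $\lambda>0$ in the case of \eqref{ls}. An invaded seed remains invaded at all later times.

\begin{lem}\label{step}
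For every finite $L\ge\rho$, there are deterministic constants $t_0,\eps_0>0$ with the following property, for \eqref{ls} and for \eqref{rd} with $\eps\le\eps_0$. If $x$ and $y$ are $L$-seeds with $|x-y|\le3L$, and if $x$ is invaded at time $t$, then $y$ is invaded at time $t+t_0$.
\end{lem}

\begin{proof}
By translation and comparison, and by the homogeneity of \eqref{ls}, we may assume that $x=0$, that $t=0$, and that the initial condition is $w_0$. The solution is then nondecreasing in time.

Assume that the conclusion fails. There are then media $b_n$, times $t_n\to+\infty$ and, in the case of \eqref{rd}, parameters $\eps_n\to0$, for which the solution $u_n$ or $v_n$ has not invaded $y$ at time $t_n$. After extraction, $y$ does not depend on $n$, and $b_n$ converges locally uniformly to a $K$-Lipschitz function $b$.

Let $\Omega$ be the open set of the points which have a neighborhood in which $u_n(t,\cdot)\ge9/10$, respectively $v_n(t,\cdot)>0$, for some fixed $t$ and all large $n$. It contains $B_{\rho/2}$. Where $u_n\ge9/10$, the function $1-u_n$ is a subsolution of $z_t=\Delta z-c\eps_n^{-2}z$. It is therefore exponentially small in the interior of this region. Hence, for every compact set $E\subset\Omega$, there is $t_*$ such that, for all large $n$,
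\begin{equation}\label{inside}
u_n\ge1-\eps_n^2,\quad\text{respectively }v_n\ge\lambda_n>0,\qquad\text{in }[t_*,+\infty)\times E.
\end{equation}
Set $Z=\R^2\setminus\Omega$. By \eqref{inside}, we get a contradiction if we prove that $Z$ does not meet $\ol B(y,3\rho/4)$.

\medskip\emph{Step 1: $Z$ is pinned for $F-b$.} The argument is of the type used in \cite{BS}. Assume that $\psi$ is a test function at $z\in Z$, that its region lies in $\Omega$ near $z$, and that $\kappa(\psi)<F-b(z)$. Choose $\kappa_0\ne0$ strictly between these two numbers. Let $\sigma$ be the signed distance to the boundary of the disc, or of the exterior of a disc, which has curvature $\kappa_0$ and has the same inner normal at $z$ as the region of $\psi$. We take $\sigma$ positive inside this set. There are $s,\mu>0$ such that
$$\{\sigma\ge0\}\cap\ol B(z,s)\subset\Omega\cup\{z\},\qquad\Delta\sigma+F-b_n\ge2\mu\ \text{ in }\ol B(z,s)\text{ for large }n.$$
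For $h>0$ small, the compact set
$$E=\big\{x\in\ol B(z,s);\ \sigma(x)\ge h\big\}\cup\big\{x\in\partial B(z,s);\ \sigma(x)\ge-2h\big\}$$
is contained in $\Omega$. Let $t_*$ be given by \eqref{inside}, and set
$$\xi(t,x)=\sigma(x)-2h+\mu t\quad\text{in }[0,3h/\mu]\times\ol B(z,s).$$
On the parabolic boundary of this cylinder, either $x\in E$ or $\xi\le-h$.

By \eqref{id} and \eqref{lift}, the function $\phi(\xi/\eps_n)-\eps_n^2$ is a subsolution of \eqref{rd} in the cylinder for large $n$. By \eqref{inside}, it is below $u_n(t_*+\cdot,\cdot)$ on the parabolic boundary, hence in the whole cylinder. In the case of \eqref{ls}, the same holds for $\lambda_n\Psi(\xi)$, where $\Psi\le1$ is smooth, vanishes on $(-\infty,0]$, and has a positive derivative on $(0,+\infty)$. Since $\xi(3h/\mu,z)=h>0$, we obtain $z\in\Omega$, a contradiction.

\medskip\emph{Step 2: $Z$ does not meet $\ol B(y,3\rho/4)$.} Assume that $z_0$ belongs to both sets, and let $d$ be the distance to the compact set $Z\cap\ol B_{20L}$. By a theorem of Fu \cite{Fu} on compact subsets of the plane, for almost every $r>0$, the set $\{d=r\}$ is locally a Lipschitz graph, with $\{d>r\}$ on one side and $\{d<r\}$ on the other. It is then a finite union of disjoint Jordan curves. Choose such an $r<1$ with $Kr\le\delta/2$.

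One of the boundary curves $\Gamma$ of the component of $\{d>r\}$ containing $0$ separates this component from $z_0$. We orient $\Gamma$ so that this component is on its left. By Step~1 and the proof of Lemma~\ref{parallel}, the subarcs of $\Gamma$ contained in $B_{15L}$ are barriers for $F-b-\delta/2$. For large $n$, they are thus $F'$-barriers in the medium $b_n$, in which $0$ and $y$ are $L$-seeds. Let $p$ be a point of $\Gamma$ on the segment $[0,z_0]$. The curve $\Gamma$ surrounds exactly one of the points $0$ and $z_0$.

Suppose first that $\Gamma$ surrounds $0$. Then it has a point at distance at least $|p|$ from $p$. Hence it has a subarc which starts at $p$, lies in $\ol B(p,|p|)\subset\ol B_{8L}$, and has diameter at least $|p|$. Since $|p|\ge\rho/2-1\ge\rho/4$, this contradicts (S2) for the seed $0$, with $s=\max(|p|,\rho)$.

Suppose now that $\Gamma$ surrounds $z_0$. In the same way, it has a subarc which starts at $p$, lies in $\ol B(y,7L)$, and has diameter at least $|p-z_0|$. If $|p-y|\ge\rho$, then $|p-z_0|\ge|p-y|/4$, which contradicts (S2) for the seed $y$. Thus $|p-y|<\rho$, and (S2) with $s=\rho$ implies that $\Gamma\subset B(y,2\rho)$. The left side of $\Gamma$ is its exterior, since $\Gamma$ does not surround $0$. The exterior of the smallest disc containing $\Gamma$ is then the region of an admissible test function at a point of $\Gamma$. Its curvature is negative, whereas $F'-b_n>0$ at this point by (S1). This last contradiction completes the proof.
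\end{proof}

\subsection{Proof of part (ii) of Theorems~\ref{th1} and~\ref{th2}}

Call $j\in\Z^2$ \emph{good} if $B(Lj,L)$ contains an $L$-seed, and call an edge of $\Z^2$ \emph{open} if both its ends are good. These events have a finite range of dependence, bounded independently of the integer $L$. By \eqref{seeds} and \cite{LSS}, we can fix $L$ so that the open edges dominate a Bernoulli percolation with parameter close to $1$.

Let $\mathcal C$ be the infinite cluster of this percolation and let $j_0\in\mathcal C$. Almost surely, for all $|j|$ large enough, the following two standard facts hold. First, by a Peierls argument, $j$ is within distance $C\log|j|$ of $\mathcal C$. Second, if $j\in\mathcal C$, then $j$ is joined to $j_0$ by an open path with at most $C|j|$ edges \cite{AP}.

Select an $L$-seed $y_j\in B(Lj,L)$ for every $j\in\mathcal C$. Every half-plane contains one of the discs $B(y_j,\rho)$, and so does $B_R$ for a suitable random $R$. Under the assumptions of either theorem, one of these seeds is thus invaded at time $0$. The seeds of adjacent sites are at distance at most $3L$ from each other. By Lemma~\ref{step}, there is a finite time $t_1$ such that every $y_j$, with $j\in\mathcal C$, is invaded at all times $t\ge t_1+Ct_0|j|$.

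If $c>0$ is small enough, it follows that, for large $t$, every point of $B_{ct}$ is within distance $C\log t$ of an invaded seed $y$. The disc $B(y,1)$ is then contained in $\Omega_t$ in the case of \eqref{flow}, and $u(t,\cdot)\ge1-2\eps^2$ in this disc in the case of \eqref{rd}. This is the desired conclusion.

There remains the case $F>F_c=m_+$. We take $F'\in(m_+,F)$, $\delta=F-F'$, $\eta=(F'-m_+)/2$ and $\rho\ge\max(8,2/\eta)$. Every site satisfies (S1), and we call every site a seed. In the proof of Lemma~\ref{step}, Step~1 is unchanged, and it implies that $Z$ is empty. Otherwise, the largest open disc centered at $0$ and disjoint from $Z$ would be the region of a test function with curvature at most $2/\rho<F-b$. The rest of the argument is the same. Theorems~\ref{th1} and~\ref{th2} are proved.\hfill$\Box$

\end{document}
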